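\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ssection}[1]{\section[#1]{\normalsize\bf #1}}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}

\title{\large\sc Sharp uniform error estimates for threshold dynamics\\
with triple junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the multiphase threshold dynamics scheme of Merriman, Bence and
Osher converges to the motion by curvature of a planar network with triple
junctions, on any time interval on which the exact network is smooth. Nothing is
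assumed about the computed solution; in particular we do not assume that its
energy converges. With time step $\tau$, the error in Hausdorff distance is
$O(\tau^{1/2})$, junctions included. If any junction moves, the error is also
bounded below by a multiple of $\tau^{1/2}$. Both bounds persist on a grid with
spacing $h\le\tau^{3/2}$. Near a junction the truncation error in the velocity is
$O(1)$. We control its effect by showing that the scheme, linearized at a
junction, gains regularity as the heat equation does.
\end{abstract}

\ssection{Introduction}
Threshold dynamics, introduced by Merriman, Bence and Osher \cite{mbo92,mbo94},
moves interfaces by their curvature without tracking them. The characteristic
function of each phase is diffused for a short time $\tau$, and each point is then
given to the phase with the largest diffused value. The method treats any number
of phases and needs no special rule where they meet. For this reason it is widely
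used for grain growth and image segmentation. With two phases the scheme has a
comparison principle, and its convergence has long been understood
\cite{evans,bg}. With three or more phases there is no such principle. The
convergence theorems for that case \cite{lo16,lo20,ll} are conditional: they
assume that the energies of the computed solutions converge to the energy of the
limit, and they give no rate. Computations and formal expansions
\cite{ruuth,eo} indicate that junctions reduce the accuracy from $O(\tau)$ to
$O(\tau^{1/2})$.

In this paper we prove convergence for smooth planar networks without such an
assumption, and we show that the order is exactly $1/2$ whenever a junction moves.
The idea comes from Beale's analysis of the immersed interface method
\cite{beale15}, which builds on \cite{bealay,smooth}. There a truncation error
confined to a layer of width $h$ is smaller by a factor of $h$ in a weaker norm.
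The smoothing of the discrete diffusion turns this weak bound into a uniform bound
on the solution error, and it also absorbs terms containing a derivative of the
error. In our problem the layer is a neighborhood of each junction of size
$\tau^{1/2}$. The discrete diffusion is the threshold scheme itself, linearized at
a junction, and we have to establish its smoothing properties.

We begin with the exact problem. The plane, or a flat two-dimensional torus, is
divided into finitely many open phases $\Omega_i(t)$ by a compact network
$\Gamma(t)$. The network consists of finitely many embedded arcs, the edges, which
meet only at their endpoints. Each edge separates two different phases. Each
endpoint is a junction, where exactly three edges meet at angles of $120^\circ$. We
write an edge as $X(s,t)$, with arclength $0\le s\le\ell(t)$ and unit normal $\nu$
obtained by rotating $X_s$ counterclockwise. The law of motion is
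\beq\label{mcf}
 X_t\cdot\nu=\kappa\,,\qquad X_{ss}=\kappa\nu\,.
\eeq
We call $\Gamma(t)$ a smooth solution on $[0,T]$ if it has this structure for each
$t$, and if $\ell>0$ and $X$ are $C^\infty$ up to the ends of the edges and of the
time interval. For the existence of such solutions see \cite{br,mnt}.

The scheme is as follows. Let $t_n=n\tau$ and
$G(x)=(4\pi\tau)^{-1}e^{-|x|^2/4\tau}$. Functions on the torus are regarded as
periodic functions on the plane. We start from $\Omega_i^0=\Omega_i(0)$. If
$\chi_i^n$ is the characteristic function of $\Omega_i^n$, we set
\beq\label{scheme}
 \Theta_i=G*\chi_i^n\,,\qquad
 \Omega_i^{n+1}=\{x:\ \Theta_i(x)>\Theta_j(x)\ \mbox{ for all } j\ne i\}\,.
\eeq
The computed network $\Gamma^n$ is the set of points in none of the $\Omega_i^n$.

In practice each point $x'$ of a square grid with spacing $h$ carries the label of
a phase, and the convolution is replaced by
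\beq\label{grid}
 \Theta_i(x)=h^2\sum_{x'\ {\rm with\ label}\ i}G(x-x')\,.
\eeq
In this case we still define $\Omega_i^{n+1}$ by the inequalities in
\eqref{scheme}, for all $x$. At each step a grid point in $\Omega_i^n$ has label
$i$, and the labels of grid points on $\Gamma^n$ are arbitrary. Our result is the
following, with $d_H$ the Hausdorff distance.

\begin{theorem}\label{main}
Let $\Gamma(t)$ be a smooth solution of \eqref{mcf} on $[0,T]$, and let $\tau$ be
sufficiently small. Then for $t_n\le T$ the set $\Gamma^n$ produced by
\eqref{scheme} is a network of smooth edges, with the same arrangement of edges,
junctions and phases as $\Gamma(t_n)$, and
\beq\label{upper}
 \max_{t_n\le T}\,d_H\big(\Gamma^n,\Gamma(t_n)\big)\le K_T\,\tau^{1/2}\,.
\eeq
The error in each junction is at most $K_T\tau^{1/2}$, and the error in the tangent
directions is uniformly at most $K_T\tau^{1/3}$. If some junction of $\Gamma(t)$ is
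not stationary on $[0,T]$, then also
\beq\label{lower}
 \max_{t_n\le T}\,d_H\big(\Gamma^n,\Gamma(t_n)\big)\ge c_T\,\tau^{1/2}\,.
\eeq
The constants $K_T$ and $c_T>0$ depend only on the exact solution. The same
conclusions hold for the grid version \eqref{grid} if $h\le\tau^{3/2}$.
\end{theorem}

The time $T$ need not be small, but the theorem does not extend through a change
of topology. We treat the original scheme, in which all surface tensions are equal,
and we use the symmetry of the $120^\circ$ junction in an essential way. We also use
the fact that the edges are one-dimensional, so that an $H^1$ bound is a uniform
bound. Unequal tensions and three dimensions are not covered.

The error is as large as the width of the kernel $G$. For this reason we cannot
linearize the scheme at the exact junction. We linearize at the computed junction
instead. Its motion then enters the error equation, multiplied by a derivative of
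the error, and this product is of the same order as the truncation error. To close
the argument we need a separate bound on the speed of the computed junction, which
also comes from the smoothing estimates.

In Sec.~2 we introduce the linearized scheme and derive estimates for its powers.
In Sec.~3 we show that one step preserves the structure of the network, and we
classify the terms in the error equation. In Sec.~4 we prove the upper and lower
bounds. The Appendix contains a Liouville theorem and the elliptic estimate on which
Sec.~2 rests.

For two phases, the rate $O(\tau)$ was proved by Ishii \cite{ishii}, and a proof of
convergence by consistency and stability was given by Swartz and Yip \cite{sy}.
Esedo\=glu and Otto \cite{eo} found that the multiphase scheme is a minimizing
movement for a heat content energy. This structure is the basis of the conditional
theorems of Laux and Otto \cite{lo16,lo20} and Laux and Lelmi \cite{ll}, which hold
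in any dimension and past singularities. The weak-strong uniqueness theorem of
\cite{fhls} identifies the limit in \cite{lo16} with a smooth planar flow, but the
energy assumption is still needed to obtain that limit. For the vectorial
Allen--Cahn equation with suitable potentials, a rate of convergence was proved by
Fischer and Marveggio \cite{fm}. We know of no earlier unconditional convergence
theorem, or proved rate, for threshold dynamics with moving junctions. Two devices
below are familiar from the continuous problem. One is the use of graphs whose ends
slide along the reference curves (cf.\ \cite{dgk}). The other is the splitting at a
junction into Dirichlet and Neumann parts (cf.\ \cite{tw}).

Throughout we use
\beq\label{params}
 \eps=\sqrt{2\tau}\,,\qquad \La=|\log\eps|\,,\qquad \theta=\eps^{7/10}\,,
\eeq
and $\eps$ is assumed small. A quantity is called negligible if it is $O(\eps^N)$ for
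every $N$, as is the tail of $G$ beyond a fixed multiple of $\eps\La$. Positive
constants $K,c$ may depend on the exact solution but not on $\tau$ or $n$. The $L^p$
norm is $\|\cdot\|_p$.

\ssection{Operators on the triod}
A triod is the union of three rays from the origin at angles of $120^\circ$. A small
normal displacement of it is a function $f=(f_1,f_2,f_3)$ on $[0,\infty)$. We first
measure lengths in units of $\eps$. Let
\[
 g(s)=(2\pi)^{-1/2}e^{-s^2/2}\,,\qquad
 b(s,r)=(2\pi)^{-1/2}e^{-(s^2+sr+r^2)/2}\,,
\]
and let $A$, $B$ be the integral operators over $0<r<\infty$ with kernels $g(s-r)$,
$b(s,r)$. We will see in Sec.~3 that the linearized scheme is
\beq\label{Sdef}
 (\cS f)_k=\frac1w\Big(2Af_k-\sum_{l\ne k}Bf_l\Big)\,,\qquad w=2A1+B1\,.
\eeq
This formula defines $\cS f(s)$ for $s\ge-1$. In that range $w$ lies between two
positive constants, and $w-2$ and its derivatives are $O(e^{-cs^2})$. The kernel of
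$\cS$ and each of its $s$-derivatives are $O(e^{-c(s-r)^2})$. Norms will always be
taken over $s\ge0$.

On functions with $f_1+f_2+f_3=0$ the operator acts in each component as $\cS_N$,
and on functions with $f_1=f_2=f_3$ it acts as $\cS_D$, where
\beq\label{split}
 \cS_N=w^{-1}(2A+B)\,,\qquad \cS_D=2w^{-1}(A-B)\,.
\eeq
Both $\int_0^\infty g(s-r)(r-s)\,dr$ and $\int_0^\infty b(s,r)(r+s/2)\,dr$ are equal to
$g(s)$. From this and the definition of $w$ we have
\beq\label{inv}
 \cS_N1=1\,,\qquad \cS_Ds=s\,,\qquad \cS_D1<1\,.
\eeq
The two identities express invariance under translation and rotation.

The kernels of $2A+B$ and $2(A-B)$ are $(2\pi)^{-1/2}e^{-(s^2+r^2)/2}$ times
\[
 2e^{sr}+e^{-sr/2}\qquad\mbox{and}\qquad 2e^{sr}-2e^{-sr/2}\,,
\]
respectively. These are power series in $sr$ with nonnegative coefficients. Thus for
$s,r\ge0$ the kernels are symmetric, nonnegative and positive semidefinite. By
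\eqref{inv} and Schur's test, $\cS$ is self-adjoint on $L^2(w\,ds)^3$ with spectrum in
$[0,1]$. The next lemma says that $I-\cS$ controls two derivatives, up to the
junction. Its proof is in the Appendix.

\begin{lemma}\label{ell}
For $f\in L^2(0,\infty)^3$ we have $\|(\cS f)''\|_2\le K\|f-\cS f\|_2$.
\end{lemma}

We now return to the physical length $\sig=\eps s$. We write $S$ for the rescaled
operator, $(Sf)(\sig)=(\cS f(\eps\,\cdot))(\sig/\eps)$, and similarly $S_N$.

\begin{lemma}\label{smoothing}
For $m\ge1$ and $j=0,1,2$,
\beq\label{sm1}
 \|\pa^jS^mf\|_2\le K(m\tau)^{-j/2}\|f\|_2\,,\qquad
 \|\pa^jS^mf\|_2\le K(m\tau)^{-j/2-1/4}\|f\|_1\,,
\eeq
and $\|S^mf\|_\infty\le K(m\tau)^{-1/4}\|f\|_2$. For $m\ge0$,
\beq\label{sm2}
 |(S^{m+1}f-S^mf)(0)|\le K(m+1)^{-5/4}\big(|f(0)|+\eps^{-1/2}\|f\|_2\big)\,.
\eeq
\end{lemma}

\begin{proof}
By scaling it is enough to consider $\cS$. Since $\lambda^{m-1}(1-\lambda)\le1/m$ on
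$[0,1]$, the spectral theorem gives
\beq\label{spec}
 \|\cS^mf\|_2\le K\|f\|_2\,,\qquad \|(I-\cS)\cS^{m-1}f\|_2\le Km^{-1}\|f\|_2\,.
\eeq
With Lemma \ref{ell} this proves the first estimate in \eqref{sm1} for $j=0,2$. On the
half-line, $\|v'\|_2^2\le K\|v\|_2\|v''\|_2$ and $\|v\|_\infty^2\le2\|v\|_2\|v'\|_2$.
These give the case $j=1$, and they show that $\cS^m$ has norm $O(m^{-1/4})$ from $L^2$
to $L^\infty$. By self-adjointness the same is true from $L^1$ to $L^2$.

For $m\ge2$ we write $\cS^m$ as a product of two powers, each comparable to $m$.
Composing the bounds just found gives the second estimate in \eqref{sm1}. It also
shows that $(\cS-I)\cS^m$ has norm $O(m^{-5/4})$ from $L^2$ to $L^\infty$. The cases
$m=0,1$ follow from the bounds on the kernel.
\end{proof}

The main truncation error will come from applying $S$ to a quadratic. For
$\beta,\kappa\in\R^3$ we define
\beq\label{rho}
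 \rho[\beta,\kappa]=Sq-q-\tau\kappa\,,\qquad q(\sig)=\beta\sig+\tfrac12\kappa\sig^2\,.
\eeq

\begin{lemma}\label{layer}
For $\sig\ge0$,
\beq\label{rhobd}
 |\rho[\beta,\kappa](\sig)|\le K(\eps|\beta|+\tau|\kappa|)\,e^{-\sig/\eps}\,.
\eeq
If $\omega\in\R^3$ and $\omega_1+\omega_2+\omega_3=0$, then
\beq\label{gamma}
 \int_0^\infty\omega\cdot\rho[0,\kappa](\sig)\,w(\sig/\eps)\,d\sig
 =\gamma\,\eps^3\,\omega\cdot\kappa\,,\qquad
 \gamma=\frac1{\sqrt{2\pi}}\Big(1-\frac{\pi}{3\sqrt3}\Big)>0\,.
\eeq
\end{lemma}

\begin{proof}
Convolution with $g$ on the whole line takes $s$ to $s$ and $s^2$ to $s^2+1$. Applied
to a fixed polynomial, $\cS$ differs from this convolution by $O(e^{-cs^2})$. Scaling
gives \eqref{rhobd}. Next, $\omega\cdot\cS f=\cS_N(\omega\cdot f)$, so that the first
equation in \eqref{gamma} holds with
\[
 \gamma=\frac12\int_0^\infty\!\!\int_0^\infty\big(2g(s-r)+b(s,r)\big)(r^2-s^2-1)\,dr\,ds\,.
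\]
We have $\int_0^\infty g(s-r)(r^2-s^2-1)\,dr=sg(s)$, and the integral of this is
$(2\pi)^{-1/2}$. The integral of $(r^2-s^2)\,b$ is zero by symmetry. Finally, a linear
map with Jacobian $\sqrt3/2$ takes the quadrant to a sector of angle $\pi/3$ and
$s^2+sr+r^2$ to the squared length. Hence
$\iint b=(2\pi)^{-1/2}\,2\pi/(3\sqrt3)$.
\end{proof}

Thus $\rho[0,\kappa]$ is $O(\tau)$ in maximum norm, as large as the whole displacement
in one step, but it is $O(\tau\eps)$ in $L^1$. By \eqref{sm1}, passing from $L^1$ to
$H^1$ costs a factor $(m\tau)^{-3/4}$, which is integrable in time. This is the form
in which we use the principle of \cite{beale15}.

\ssection{Consistency estimates}
We extend each exact edge smoothly a short distance past its ends, keeping $s$ as
arclength. In a fixed neighborhood of the edge there are smooth coordinates $s(x,t)$,
$D(x,t)$ with $x=X(s,t)+D\nu(s,t)$. Here $D$ is the signed distance, and
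$D_t=-X_t\cdot\nu$.

We call $\Gamma^n$ {\it admissible} if it has the following form. For each junction $P$
there is a point $p^n=P(t_n)+y^n$, with $|y^n|$ less than a small fixed constant. For
each edge there is a smooth graph
\beq\label{graph}
 Y(s)=X(s,t_n)+\ph^n(s)\,\nu(s,t_n)\,,\qquad a^n\le s\le\bar a^n\,,
\eeq
which joins the points $p^n$ of its two junctions and has the same phases on its two
sides as the exact edge. The union of these graphs is $\Gamma^n$. Norms of $\ph^n$ are
taken over all the edges. We will work under the hypothesis
\beq\label{hyp}
 \|\ph^n\|_{H^1}\le\eps\La\,,\qquad \|\pa^2\ph^n\|_2\le\eps^{0.45}\,.
\eeq

Fix a junction. We number its edges $k=1,2,3$ counterclockwise, with indices mod $3$,
and orient them away from it, so that $X_k(0,t)=P(t)$. (Reversing an edge changes the
signs of $\nu$, $\kappa$ and $\ph$.) Let $e_k$, $\nu_k$, $\kappa_k$ be the unit tangent,
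normal and curvature at $P(t)$. Then $\sum\nu_k=0$, and
$y=\frac23\sum(\nu_k\cdot y)\nu_k$ for any vector $y$. We have
\beq\label{aalpha}
 a_k^n=s_k(p^n,t_n)\,,\qquad\mbox{and we set}\qquad
 \alpha_k^n=\nu_k\cdot y^n-D_k(p^n,t_n)\,.
\eeq
Both are smooth functions of $(y^n,t_n)$. At $y^n=0$ the first vanishes, and the second
vanishes to second order. Since $D_k(p^n,t_n)=\ph_k^n(a_k^n)$, it follows that
$|y^n|\le K\|\ph^n\|_\infty$. From \eqref{hyp} and Sobolev's inequality,
\beq\label{sup}
 |y^n|+\|\ph^n\|_\infty\le K\eps\La\,,\qquad
 \|\pa\ph^n\|_\infty\le K\eps^{0.725}\La^{1/2}\le\theta/\La^2\,.
\eeq

To localize the error we use $\zeta_k(s,t)=\zeta(s/\ell_k(t))$, where $\zeta$ is smooth,
equal to $1$ on $(-\infty,0.6]$, and zero on $[0.8,\infty)$. The unknown attached to the
junction is $u^n=(u_1^n,u_2^n,u_3^n)$, with
\beq\label{udef}
 u_k^n(\sig)=\zeta_k(s,t_n)\big(\ph_k^n(s)+\alpha_k^n\big)\,,\qquad
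 s=a_k^n+\sig\,,\quad\sig\ge0\,,
\eeq
extended by zero for large $\sig$. The constant $\alpha_k^n$ is included so that
\beq\label{u0}
 u_k^n(0)=\nu_k\cdot y^n\,,\qquad \sum_ku_k^n(0)=0\,,\qquad
 y^n=\tfrac23\sum_ku_k^n(0)\,\nu_k\,.
\eeq
Finally, let $\kappa^n$ and $\beta^n$ be the vectors with components $\kappa_k$ and
$\kappa_k\,e_k\cdot y^n$ at time $t_n$.

\begin{lemma}\label{step}
Suppose $\Gamma^n$ is admissible, \eqref{hyp} holds, and $t_{n+1}\le T$. Then
$\Gamma^{n+1}$ is admissible, with
\beq\label{crude}
 |y^{n+1}-y^n|\le K\eps\theta\,,\qquad
 \|\pa^j\ph^{n+1}\|_\infty\le K_j\La\,\eps^{1-j}\quad(j\ge0)\,.
\eeq
At each junction
\beq\label{erreq}
 u^{n+1}=Su^n+\rho[\beta^n,\kappa^n]+\eta^n+F^n\,,
\eeq
where $\eta^n=0$ for $\sig>\eps\La$, $F^n=0$ for $\sig\le\eps\La$, and
\beq\label{etaF}
 \|\eta^n\|_\infty\le K\eps\theta^2\,,\qquad
 \|F^n\|_2\le K\tau\eps+K\big(\tau+|y^{n+1}-y^n|\big)\|\ph^n\|_{H^1}\,.
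\eeq
\end{lemma}

The rest of this section is the proof. We omit the superscript $n$ where no confusion
can result.

\medskip
{\it The new network near a junction.}
We place the origin at $p^n$ and, for now, use $\eps$ as the unit of length. For each $k$
we write $x=\xi e_k+z\nu_k$. By \eqref{sup}, in the disc $|x|\le4\La$ the network
$\Gamma^n$ consists of three graphs $z=f_k(\xi)$, $\xi\ge0$, with $f_k(0)=0$ and
$|f_k'|\le\theta/\La$. Thus $f_k=O(\theta)$. We extend $f_k$ by zero beyond the disc.

Let $W_k$ be the closed sector between the rays along $e_{k-1}$ and $e_k$. We number the
three phases at the junction like these sectors and put $\Psi_k=\Theta_k-\Theta_{k+1}$.
For $|x|\le3\La$ all other $\Theta_i$ are negligible, so they are never the largest. Let
$\Psi_k^0=G*(1_{W_k}-1_{W_{k+1}})$. Accounting for the thin regions between the rays and
the graphs, we have for $|x|\le3\La$
\beq\label{Psi}
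 \Psi_k(x)=\Psi_k^0(x)+\sum_lc_{kl}\int_0^\infty\!\!\int_0^{f_l(r)}
   G(x-re_l-z'\nu_l)\,dz'\,dr\,,
\eeq
where $c_{kk}=2$ and $c_{kl}=-1$ for $l\ne k$. The omitted remainder is negligible, with
all its derivatives. In particular $\Psi_k-\Psi_k^0$ and each of its derivatives are
$O(\theta)$.

The reflection $z\to-z$ exchanges $W_k\subset\{z\le0\}$ with $W_{k+1}$. Therefore
$\Psi_k^0$ is odd in $z$, and
$\Psi_k^0(x)=\int_{W_k}G(x-x')(1-e^{-2zz'})\,dx'$, where $z'=\nu_k\cdot x'$. Within a
bounded distance of any $x\in W_k$ there is a unit disc in $W_k$ on which $z'\le-1$.
Hence
\beq\label{sign}
 \Psi_k^0\ge c\min(1,|z|)\ \mbox{ on }W_k\,,\qquad
 \Psi_k^0\le-c\min(1,|z|)\ \mbox{ on }W_{k+1}\,.
\eeq
The divergence theorem gives
$\nabla\Psi_k^0=-\sum_lc_{kl}\,\nu_l\int_0^\infty G(x-re_l)\,dr$. For $l\ne k$ we have
$\nu_k\cdot\nu_l=-\frac12$ and $|\xi e_k-re_l|^2=\xi^2+\xi r+r^2$, so that
\beq\label{grad}
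 \nabla\Psi_k^0(\xi e_k)=-(2\pi)^{-1/2}\,w(\xi)\,\nu_k\,.
\eeq

We can now identify $\Gamma^{n+1}$ for $|x|\le2\La$. By \eqref{sign}, a point of $W_k$ at
distance more than $K\theta$ from the rays belongs to the new phase $k$. By
\eqref{grad} there is a small fixed $c_0$ such that $\pa_z\Psi_k\le-c$ in the strip
$-1\le\xi\le2\La$, $|z|\le c_0$. The zero set of $\Psi_k$ in this strip is thus a smooth
graph $Z_k$, with height and slope $O(\theta)$.

On $Z_k$ the phases $k$ and $k+1$ are tied, and $\Psi_{k+1}$ is their lead over the third
phase. This lead is $O(\theta)$ at $\xi=0$. Since $\nu_{k+1}\cdot e_k=-\sqrt3/2$,
\eqref{grad} shows that its derivative along $Z_k$ is at least $c$ for $|\xi|\le c_0$,
if $c_0$ is small enough. By \eqref{sign}, $\Psi_{k+1}>0$ at all points within $K\theta$
of the $k$th ray with $\xi\ge c_0/2$. Thus the part of $Z_k$ with $\xi\ge-c_0$ contains
exactly one point where the three values $\Theta_l$ agree, and this point is
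$O(\theta)$. It lies on all three graphs, so it is the same for each $k$; we call it
$p^{n+1}$. A tie for the largest value in $|x|\le c_0$ lies on some $Z_k$ and has
$\Psi_{k+1}\ge0$. Outside this disc, near the $k$th ray, only the phases $k$ and $k+1$ can
be largest. We conclude that $\Gamma^{n+1}$ consists of the three parts of the $Z_k$ which
start at $p^{n+1}$ and go outward, and that they separate the proper phases.

On $Z_k$ both $z$ and $z'$ in \eqref{Psi} are $O(\theta)$. Taylor expansion and
\eqref{grad} give
\[
 0=\sqrt{2\pi}\,\Psi_k=-w(\xi)z+2Af_k(\xi)-\sum_{l\ne k}Bf_l(\xi)+O(\theta^2)\,.
\]
In physical units, which we use from now on, the new edge therefore satisfies
\beq\label{newz}
 z=(Sf)_k(\xi)+O(\eps\theta^2)\,,\qquad -K\eps\theta\le\xi\le2\eps\La\,.
\eeq

\medskip
{\it The new network elsewhere.}
Let $s_0$ be at least $\eps\La/2$ from both ends of the interval in \eqref{graph}. The disc
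of radius $\eps\La/4$ about $Y(s_0)$ meets no other edge. In this disc the edge is within
$K\eps\theta$ of the line through $Y(s_0)$ parallel to $X_s(s_0)$. Let $\Psi$ be the
difference of the two relevant $\Theta_i$. In the disc of half the radius it differs from
the corresponding function for the line by $O(\theta)$, and its derivatives of order $j$
differ by $O(\theta\eps^{-j})$. As before, $\Gamma^{n+1}$ is there a single graph over the
line, with height $O(\eps\theta)$ and slope $O(\theta)$. A point farther than $\eps\La/8$
from $\Gamma^n$ stays in its phase.

These three cases cover all points. Each new edge is a curve within $K\eps\theta$ of the old
one, joining the new junctions, along which $s(x,t_{n+1})$ is strictly increasing. Thus
$\Gamma^{n+1}$ is admissible. The edge lies in the zero set of a function $\Psi$ with
$|\nabla^j\Psi|\le K_j\eps^{-j}$ and $|\nu\cdot\nabla\Psi|\ge c/\eps$, so implicit
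differentiation gives $|\pa^j\ph^{n+1}|\le K_j\eps^{1-j}$ for $j\ge1$. Since the exact network
moves by $O(\tau)$, we have proved \eqref{crude}. Writing $\Delta=|y^{n+1}-y^n|$, we obtain
from \eqref{aalpha}
\beq\label{shifts}
 |a_k^{n+1}-a_k^n|\le K(\tau+\Delta)\,,\qquad
 |\alpha_k^{n+1}-\alpha_k^n|\le K\big(|y^n|\Delta+\Delta^2+\tau|y^n|^2\big)\,.
\eeq

\medskip
{\it The error equation for $\sig\le\eps\La$.}
At $P$ the gradients of $s_k$ and $D_k$ are $e_k$ and $\nu_k$, and the Hessian of $D_k$ is
$-\kappa_ke_k\otimes e_k$. Let $x=p^n+\xi e_k+z\nu_k$ be within $K\eps\La$ of $P$. We expand
at $P$ and subtract the same expansions for the point $p^n$. With $q$ formed from
$\beta^n,\kappa^n$ as in \eqref{rho}, the result is
\beq\label{coords}
 \begin{aligned}
 D_k(x,t_n)+\alpha_k^n&=u_k(0)+z-q_k(\xi)+O(\eps^3\La^3)\,,\\
 s_k(x,t_n)-a_k^n&=\xi+O(\eps^2\La^2)\,.
 \end{aligned}
\eeq
If $x$ is on the old edge, the left side of the first line is $u_k(s_k-a_k^n)$. Using
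\eqref{sup}, we find that in the disc of radius $4\eps\La$
\beq\label{fu}
 f=u-u(0)+q+O(\eps^2\theta)\,.
\eeq

Now let $x$ be the point of the new edge with $s_k(x,t_{n+1})=a_k^{n+1}+\sig$, where
$0\le\sig\le\eps\La$. By \eqref{inv} and \eqref{u0}, $S$ leaves the constant vector $u(0)$
fixed. Combining \eqref{newz}, \eqref{coords} and \eqref{fu}, we get
\[
 D_k(x,t_n)+\alpha_k^n=(Su+Sq-q)_k(\xi)+O(\eps\theta^2)\,.
\]
In passing to time $t_{n+1}$, $D_k$ changes by $-\tau\kappa_k+O(\tau\eps\La)$ and $\alpha_k$
changes by $O(\eps^2\La\theta)$. Thus
\[
 u_k^{n+1}(\sig)=\big(Su+\rho[\beta^n,\kappa^n]\big)_k(\xi)+O(\eps\theta^2)\,.
\]
By \eqref{shifts} and \eqref{coords}, $\xi-\sig=O(\eps\theta)$. Both $u-u(0)$ and $q$ are
$O(\eps\theta)$ on $[0,4\eps\La]$, and $q'=O(\eps\La)$, so the derivative of $Su+\rho$ is
$O(\theta)$ on $[-\eps,2\eps\La]$. We may therefore replace $\xi$ by $\sig$ with an error
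$O(\eps\theta^2)$. This proves the estimate for $\eta^n$.

\medskip
{\it The error equation for $\sig>\eps\La$.}
Here $\rho$ is negligible, and on each component $S$ agrees, up to negligible terms, with
convolution by $g_\eps=\eps^{-1}g(\cdot/\eps)$. We drop the index $k$. For $\sig>0.9\,\ell$ we
have $u^{n+1}=0$, while $Su^n$ and $\rho$ are negligible in $L^2$. So we suppose
$\sig\le0.9\,\ell$. Let $x$ again be the point of the new edge with
$s(x,t_{n+1})=a^{n+1}+\sig$, and let $s_0=s(x,t_n)$. By \eqref{shifts},
\beq\label{s0}
 |s_0-a^n-\sig|\le K(\tau+\Delta)\le\eps\,.
\eeq
We extend $\ph$ linearly past the ends of its interval; the extension makes a negligible
contribution below. For a function $v$ on that interval we put
\[
 Mv(\sig)=\eps^{-1}\int e^{-|a^n+\sig-s|/\eps}\,|v(s)|\,ds\,,\qquad\mbox{so that}\quad
 \|Mv\|_2\le2\|v\|_2\,.
\]

We use Cartesian coordinates $(\xi,z)$ along the tangent and normal at $X(s_0,t_n)$, and we
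let $\kappa$ be the curvature there. With $\lambda=(1-\kappa\ph(s_0))^{-1}$ and
$|r|\le\eps\La/2$, the point $Y(s_0+r)$ has coordinates
\[
 \xi=r/\lambda+O(\theta r^2)\,,\qquad
 z=\ph(s_0+r)+\tfrac12\kappa r^2+O\big(|r|^3+\|\ph\|_\infty r^2\big)\,.
\]
Since $|\ph'|\le\theta$, the old edge is the graph of
\beq\label{fbulk}
 f(\xi)=\ph(s_0+\lambda\xi)+\tfrac12\kappa\xi^2
   +O\big(|\xi|^3+(\|\ph\|_\infty+\theta^2)\,\xi^2\big)\,.
\eeq
The new point is $x=(0,z)$ with $z=D(x,t_n)$. The condition $\Psi(x)=0$ says that
\[
 \int_{|\xi|\le\eps\La/8}g_\eps(\xi)\int_0^{(f(\xi)-z)/\eps}g(v)\,dv\,d\xi
\]
is negligible. The upper limit of the inner integral is $O(\theta)$, and $g$ is even. Hence
$z=\int g_\eps f\,d\xi+O(\eps\theta^3)$. We note that $\eps\theta^3\le\tau\eps$ and
$\theta^2\le\eps$, so that \eqref{fbulk} gives
\[
 D(x,t_n)=(g_{\lambda\eps}*\ph)(s_0)+\tau\kappa+O\big(\tau\eps+\tau\|\ph\|_\infty\big)\,.
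\]
Because $\pa_\mu g_\mu=\mu g_\mu''$ and $\lambda-1=O(\eps\La)$, replacing $g_{\lambda\eps}$ by
$g_\eps$ makes an error $O(\tau\eps\La\,M\ph'')$. Also
$D(x,t_{n+1})=D(x,t_n)-\tau X_t\cdot\nu+O(\tau^2)$. If $s_0\ge0$ then $X_t\cdot\nu=\kappa$. If
$a^n\le s_0<0$, the two differ by $O(|a^n|)=O(\|\ph\|_\infty)$. The curvature terms therefore
cancel, and
\beq\label{bulk}
 \ph^{n+1}(a^{n+1}+\sig)=(g_\eps*\ph)(s_0)
  +O\big(\tau\eps+\tau\|\ph\|_\infty+\tau\eps\La\,M\ph''\big)\,.
\eeq

It remains to pass from $\ph$ to $u$. We add $\alpha^{n+1}$ on the left and $\alpha^n$ on the
right. By \eqref{shifts} they differ by $O(\tau\eps+\Delta\|\ph\|_\infty)$. We then multiply by
the cutoff, whose values at $(a^{n+1}+\sig,t_{n+1})$ and $(s_0,t_n)$ differ by $O(\tau)$. For
$\tilde\ph=\ph+\alpha^n$, the identity $rg_\eps(r)=-\eps^2g_\eps'(r)$ gives
\[
 g_\eps*(\zeta_k\tilde\ph)-\zeta_k\,(g_\eps*\tilde\ph)
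  =\eps^2(\pa_s\zeta_k)\,g_\eps*\ph'+O(\tau\|\ph\|_\infty)\,.
\]
The first term on the left, at $s_0$, is $Su(s_0-a^n)$ up to a negligible error. Finally we move
the point of evaluation to $\sig$, using \eqref{s0}. Altogether,
\[
 |F^n|\le K\tau\eps+K(\tau+\Delta)\big(\|\ph\|_\infty+M\ph'\big)+K\tau\eps\La\,M\ph''\,.
\]
Since $\La\|\ph''\|_2\le1$, taking the $L^2$ norm completes the proof of \eqref{etaF}.

\medskip
{\it The grid version.}
The sum \eqref{grid} is a quadrature for $G*\chi_i^n$. The cells which meet $\Gamma^n$ lie within
$2h$ of it, and $\Gamma^n$ has length $O(\eps)$ in any disc of radius $\eps$. On the other cells
we use the bounds for the derivatives of $G$. It follows that the $j$th derivatives of the
quadrature error are $O(h\eps^{-1-j})=O(\tau\eps^{-j})$. Since $\tau\le\theta$, the description
of $\Gamma^{n+1}$ is not affected. The height $z$ in \eqref{newz} and \eqref{bulk} changes by
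$O(\tau\eps)$, which is within the stated errors. Thus Lemma \ref{step} holds in this case also.

\ssection{The error in the network}
We prove by induction on $n$ that $\Gamma^l$ is admissible and satisfies \eqref{hyp} for $l\le n$,
and that at every junction
\beq\label{speed}
 |y^{l+1}-y^l|\le K_*\tau\,,\qquad l<n\,.
\eeq
The constant $K_*\ge1$ will be chosen shortly. Until the induction is complete, constants $K$ do
not depend on $K_*$, although the smallness of $\eps$ may. The statement is true for $n=0$,
since $\ph^0=0$ and $y^0=0$.

Assume it for some $n$ with $t_{n+1}\le T$. Then Lemma \ref{step} applies for each $l\le n$. With
$R^l=\rho[\beta^l,\kappa^l]+\eta^l+F^l$ we have
\beq\label{duh}
 u^{l+1}=R^l+\sum_{m=1}^lS^mR^{l-m}\,.
\eeq

We first extend \eqref{speed} to $l=n$. Subtracting two cases of \eqref{duh} gives
\beq\label{diff}
 u^{n+1}-u^n=R^n+\sum_{m=0}^{n-1}(S^{m+1}-S^m)R^{n-1-m}\,.
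\eeq
We evaluate at $\sig=0$ and apply \eqref{sm2} to each part of $R$. By \eqref{rhobd} and
\eqref{etaF}, the parts $\rho[0,\kappa^l]$ and $\eta^l$ contribute at most $K\tau$. Next,
$F^l(0)=0$ for all $l\le n$, and for $l<n$ we have $\|F^l\|_2\le KK_*\tau\eps\La$ by
\eqref{speed}. These parts contribute at most $KK_*\tau\eps^{1/2}\La$.

For the parts $\rho[\beta^l,0]$ the same argument would give only $K\tau\La$. We use instead the
slow variation of $\beta^l$. Set $\beta^l=0$ for $l<0$. Since $\beta^0=0$, \eqref{sup} and
\eqref{speed} imply that for all $m\ge0$
\[
 |\beta^{n-1-m}-\beta^n|\le K\min\{\eps\La,\,K_*(m+1)\tau\}
  \le KK_*\La\,\eps^{9/8}(m+1)^{1/8}\,.
\]
For $f\in L^2$, $S^mf\to0$ uniformly by Lemma \ref{smoothing}, and so
$f=-\sum_{m\ge0}(S^{m+1}-S^m)f$. We apply this to $f=\rho[\beta^n,0]$. The contribution of these
parts to \eqref{diff} becomes
\[
 \sum_{m=0}^\infty(S^{m+1}-S^m)\,\rho[\beta^{n-1-m}-\beta^n,0]\,.
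\]
By \eqref{sm2} and \eqref{rhobd}, its value at $0$ is at most
\[
 KK_*\La\,\eps^{17/8}\sum_{m\ge0}(m+1)^{-9/8}\le KK_*\tau\eps^{1/8}\La\,.
\]
We now use \eqref{u0} and the fact that each $\nu_k$ changes by $O(\tau)$ in one step. We obtain
\[
 |y^{n+1}-y^n|\le K_0\tau+KK_*\tau\eps^{1/8}\La\,,
\]
where $K_0$ does not depend on $K_*$ or $n$. We fix $K_*=K_0+1$. Then for small $\eps$,
\eqref{speed} holds for $l=n$.

Next we recover \eqref{hyp}. Let $E^l$ be $\eps$ plus the sum of $\|u^l\|_{H^1}$ over the junctions.
The sets where the cutoffs equal $1$ cover every edge, and $|\alpha_k^l|\le K\eps^2\La^2$. Thus
$|y^l|+\|\ph^l\|_{H^1}\le KE^l$ for $l\le n+1$. From \eqref{rhobd}, \eqref{etaF} and \eqref{speed},
\beq\label{forcing}
 \|\rho[\beta^l,\kappa^l]+\eta^l\|_1+\|F^l\|_2\le KK_*\tau E^l\,,\qquad l\le n\,.
\eeq
Here the two terms concentrated at the junction have gained a factor from the width of the layer.

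The first term in \eqref{duh} is not smoothed by $S$, and we treat it by interpolation. The same
estimates, with \eqref{hyp}, give $\|R^l\|_2\le K\eps^{5/2}\La$ for small $\eps$. On the other hand
$R^l=u^{l+1}-Su^l$ is smooth. By \eqref{crude} and the bounds on the kernel of $S$,
$\|\pa^NR^l\|_2\le K_N\La\eps^{1-N}$. We apply the inequality
$\|\pa^jv\|_2\le K\|v\|_2^{1-j/N}\|\pa^Nv\|_2^{j/N}$ on the half-line, with $N=100$, and find
\beq\label{last}
 \|R^l\|_{H^1}\le\eps\,,\qquad \|\pa^2R^l\|_2\le K\eps^{0.47}\La\,.
\eeq

Now \eqref{duh}, \eqref{sm1}, \eqref{forcing} and \eqref{last} give, for $l\le n$,
\[
 E^{l+1}\le K_1\eps+K_1K_*\sum_{m=1}^l\tau(m\tau)^{-3/4}E^{l-m}\,,
\]
with a constant $K_1\ge1$. We choose $\mu$ so that
$K_1K_*\int_0^\infty t^{-3/4}e^{-\mu t}\,dt\le\frac12$. The integrand is decreasing, so the
corresponding sum is smaller than the integral. Thus $E=\max_{l\le n+1}e^{-\mu t_l}E^l$ satisfies
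$E\le K_1\eps+E/2$, and
\beq\label{H1}
 E^l\le2K_1e^{\mu T}\eps\,,\qquad l\le n+1\,.
\eeq
For small $\eps$ this implies the first half of \eqref{hyp} at step $n+1$. For the second half we
use \eqref{sm1} with $j=2$, and $E^l\le K\eps\La$:
\[
 \|\pa^2u^{n+1}\|_2\le K\eps^{0.47}\La+KK_*\,\eps\La\sum_{m\ge1}\tau(m\tau)^{-5/4}
  \le K\eps^{0.47}\La+KK_*\eps^{1/2}\La\,.
\]
The sum of these over the junctions bounds $\|\pa^2\ph^{n+1}\|_2$, and it is less than
$\eps^{0.45}$ for small $\eps$. The induction is complete. By \eqref{H1}, $\|\ph^n\|_\infty$ and
$|y^n|$ are $O(\eps)$ for $t_n\le T$. This proves \eqref{upper} and the estimate for the junctions.
The estimate for the tangents follows from \eqref{sup}.

We turn to the lower bound. Suppose the junction $P$ is not stationary. By \eqref{mcf} its
curvatures are $\kappa_k=P'\cdot\nu_k$. The vector $\kappa(t)$ therefore has components with sum
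zero, and it does not vanish identically. We can choose $\omega\in\R^3$, with sum zero, and
$t_*\le T$ so that
\[
 J=\int_0^{t_*}\omega\cdot\kappa(t)\,dt\ne0\,.
\]
Let $v^n=\omega\cdot u^n$ and $U=\max_n\|u^n\|_\infty$. For a small fixed $r$, let $\psi$ be smooth,
with $0\le\psi\le1$, $\psi=1$ on $[0,r]$, and $\psi=0$ beyond $2r$. In the inner product with weight
$w(\sig/\eps)$, \eqref{erreq} gives
\beq\label{test}
 \langle v^{n+1}-v^n,\psi\rangle=\langle v^n,S_N\psi-\psi\rangle
   +\langle\omega\cdot R^n,\psi\rangle\,.
\eeq
Since $S_N1=1$ and $\psi$ is constant near $0$, we have $\|S_N\psi-\psi\|_1\le K_r\tau$. In the last
term, $\rho[\beta^n,0]$ contributes at most $K\tau U$, by \eqref{rhobd} and \eqref{u0}. The part
$\eta^n$ contributes $O(\tau\theta^2\La)=o(\tau\eps)$. We now know that $\|F^n\|_2\le K\tau\eps$, so
$F^n$ contributes at most $Kr^{1/2}\tau\eps$. By \eqref{gamma}, the remaining part $\rho[0,\kappa^n]$
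contributes $2\gamma\tau\eps\,\omega\cdot\kappa^n$, up to a negligible error. Summing \eqref{test}
over $t_{n+1}\le t_*$, we find
\[
 2\gamma|J|\,\eps\le K_rU+Kr^{1/2}\eps+o(\eps)\,.
\]
We fix $r$ so that $Kr^{1/2}\le\gamma|J|$. Then $U\ge c\eps$ for small $\eps$.

To relate $U$ to the Hausdorff distance, consider a point $Y(s)$ with $s$ at least $\eps\La$ from the
ends of its interval. Since $\ph^n$ and $y^n$ are $O(\eps)$, the nearest point of $\Gamma(t_n)$ is
$X(s,t_n)$, and so $|\ph^n(s)|\le d_H(\Gamma^n,\Gamma(t_n))$. On the two end pieces $\ph^n$ varies by
at most $\eps\theta$, by \eqref{sup}, and $\alpha_k^n=O(\eps^2)$. Thus
$U\le K\max_nd_H(\Gamma^n,\Gamma(t_n))+K\eps\theta$, and \eqref{lower} follows. This completes the
proof of Theorem \ref{main}.

\appendix
\ssection{Appendix}
We determine the functions of moderate growth which are fixed by the linearized scheme, and then
deduce Lemma \ref{ell} by a standard compactness argument. Because of \eqref{split} we may let
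$\cS$ stand for one of the scalar operators $\cS_N$, $\cS_D$. In the first case we extend functions
to $\R$ as even functions and set $v_0(s)=1$. In the second we extend them as odd functions and set
$v_0(s)=s$. Let $\cS_0f$ be the convolution of $g$ with the extension of $f$, restricted to
$s\ge0$, and let $\cR=\cS-\cS_0$. The kernel of $\cR$ is a linear combination of
\[
 (2/w(s)-1)\,g(s-r)\,,\qquad b(s,r)/w(s)\,,\qquad g(s+r)\,.
\]
For $s,r\ge0$, this kernel and each of its $s$-derivatives are therefore $O(e^{-c(s^2+r^2)})$. By
\eqref{inv}, $\cR v_0=0$.

\begin{lemma}\label{liou}
If $v$ is continuous on $[0,\infty)$, $|v(s)|\le K(1+s)^{3/2}$, and $\cS v=v$, then $v$ is a multiple
of $v_0$.
\end{lemma}

\begin{proof}
After extension we have $v-g*v=\cR v$ on $\R$, and the right side has Gaussian decay. The function
\[
 \big(1-e^{-\xi^2/2}\big)^{-1}-1-2\xi^{-2}
\]
is integrable on $\R$. It is thus the Fourier transform of a continuous function $Q_0$ which
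vanishes at infinity. With $\delta$ the Dirac mass, $Q=\delta-|s|+Q_0$ satisfies $Q-g*Q=\delta$.
Hence $v-Q*\cR v$ is unchanged by convolution with $g$, and its Fourier transform is supported at
the origin. It is therefore a polynomial, of degree at most one because of the growth condition. It
follows that for some constants $c_1,c_2$
\[
 v(s)=c_1s+c_2+o(1)\,,\qquad s\to+\infty\,.
\]

A continuous function with this behavior attains its maximum or its minimum on $[0,\infty)$. Since
$\cS_Nv$ is an average of $v$ with a strictly positive weight, $v$ must be constant in the first case.

In the second case we subtract $c_1v_0$, so that $v$ is bounded. For $a>0$ the function $v-as$ is
fixed by $\cS_D$ and attains its maximum. The maximum cannot be positive, because $\cS_D$ has a
nonnegative kernel and $\cS_D1<1$. Letting $a\to0$ we get $v\le0$. The same argument applies to
$-v$, and so $v=0$.
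\end{proof}

\bigskip
{\it Proof of Lemma \ref{ell}.}
Since $\xi^2e^{-\xi^2/2}\le2(1-e^{-\xi^2/2})$, Plancherel's theorem gives
$\|(\cS_0f)''\|_2\le2\|f-\cS_0f\|_2$. Define the seminorm
\[
 [f]=\min_{a\in\R}\|e^{-s}(f-av_0)\|_2\,.
\]
The properties of $\cR$ imply $\|\cR f\|_2+\|(\cR f)''\|_2\le K[f]$, and therefore
\beq\label{weak}
 \|(\cS f)''\|_2\le K\big(\|f-\cS f\|_2+[f]\big)\,.
\eeq
It remains to show that $[f]\le K\|f-\cS f\|_2$.

If this fails, there are $f_j\in L^2$ with $[f_j]=1$ and $f_j-\cS f_j\to0$ in $L^2$. Let $a_j$ attain
the minimum for $f_j$, and put $v_j=\cS f_j-a_jv_0$, $j\ge1$. Then $[v_j]\to1$ and
$\|e^{-s}v_j\|_2$ is bounded. By \eqref{weak}, $\|v_j''\|_2$ is bounded also. Hence $v_j(0)$ and
$v_j'(0)$ are bounded, $|v_j(s)|\le K(1+s)^{3/2}$, and a subsequence converges locally uniformly to a
function $v$. We have $v_j-\cS v_j=\cS(f_j-\cS f_j)\to0$ in $L^2$. By dominated convergence,
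$\cS v=v$ and $[v]=1$. But Lemma \ref{liou} gives $[v]=0$, a contradiction. \qed

\end{document}
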